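# Finite-time blow-up without symmetry for the fully parabolic Keller–Segel system in dimensions d ≥ 3

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We study
$$u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad \varepsilon v_t=\Delta v-\alpha v+u\qquad\text{in }\mathbb R^d,\tag{KS}$$
with $d\ge3$, $\varepsilon>0$ and $\alpha\ge0$. Data are *admissible* if $0\le u_0\in L^1\cap L^\infty$, $u_0\not\equiv0$, $|x|^2u_0\in L^1$ and $v_0\in H^1\cap W^{1,\infty}$.

We use the standard local theory. There is a unique maximal solution on $[0,T)$. It stays admissible, is smooth with $u>0$ for $t>0$, and conserves $M=\int u$. If $T<\infty$, then $\|u(t)\|_\infty$ is unbounded as $t\uparrow T$. Put $j=\nabla u-u\nabla v$ and
$$F=\int\Big(u\log u-uv+\tfrac12|\nabla v|^2+\tfrac\alpha2v^2\Big),\qquad D=\int\Big(\frac{|j|^2}{u}+\varepsilon v_t^2\Big),\qquad I=\int|x|^2u .$$
Then $F'=-D$ and $I'=-2\int x\cdot j$. Hence
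$$|I'|\le2\sqrt{ID},\qquad I(t)\le2I(0)+2t\int_0^tD.\tag{1.1}$$

### Previous results

For $\varepsilon=0$, the virial argument gives blow-up without symmetry [2, 3]. In particular, blow-up occurs if
$$I(0)<K_*M^{1+2/d}\exp\Big(-\frac{2F(0)}{dM}\Big)\tag{1.2}$$
for a suitable constant $K_*$. For $\varepsilon>0$ and $\alpha=0$, Calvez, Corrias and Ebde [3] showed that a condition of this form makes $\|u\|_{d/2}$ large when $\varepsilon$ is small. They left open whether the solution then blows up, persists or disperses.

Winkler proved finite-time blow-up for radial low-energy data in balls [12], and for radial data in $\mathbb R^d$ [13]. His key tool is an inequality $-F\le C(1+D)^\theta$, with $\theta<1$, for radial functions. The radial criterion was sharpened by Mizoguchi [10] and by Lin and Zhang [8]. Without symmetry, Horstmann and Wang [6] obtained unbounded solutions in planar domains, but their argument does not distinguish finite from infinite time. To my knowledge, all earlier finite-time blow-up theorems for (KS) with $\varepsilon>0$ and $d\ge3$ rely on radial symmetry.

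### New results

None of the following statements assumes symmetry, and $\varepsilon>0$ is arbitrary. Let $\Phi=F+\frac{dM}2\log I$, a multiple of the corrected energy of [3].

**Theorem 1.** There are $\beta=\beta(d)>0$ and $C_*=C_*(d,\varepsilon,\alpha,M)$ such that, for admissible data,
$$\Phi(0)\le-C_*\quad\Longrightarrow\quad T\le C_*|\Phi(0)|^{-\beta}.$$
If $\alpha=0$, there is $K_*=K_*(d,\varepsilon)>0$ such that (1.2) implies $T<\infty$.

The main ingredient is Winkler's inequality for arbitrary functions. Put
$$\tilde F=\int\Big(u\log(1+u)-uv+\tfrac12|\nabla v|^2+\tfrac\alpha2v^2\Big),\qquad \mathcal D=\|\Delta v-\alpha v+u\|_2^2+\|j\|_1 .$$

**Theorem 2.** There is $\theta=\theta(d)\in(0,1)$ such that
$$-\tilde F\le C(d,\alpha,M)\,(1+\mathcal D)^\theta$$
for all $0\le u\in C^1\cap L^1\cap L^\infty$ of mass $M$ and all $v\in C^2\cap H^1$.

The initial signal need not be adapted to the cells.

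**Corollary 3.** Let $(\bar u,v_0)$ be admissible, with $\bar u=0$ allowed. Let $0\le\phi\in C_c$, $\phi\not\equiv0$. For all small $s>0$, the solution with data $(\bar u+s^{-d}\phi(\cdot/s),\,v_0)$ has $T\le1$. In particular, if $\alpha=0$, the data $(A\phi,0)$ blow up for all large $A$.

In three dimensions, persistence is impossible.

**Theorem 4.** Let $d=3$ and let the data be admissible with $v_0\ge0$. Then either $T<\infty$, or $\|u(t)\|_\infty\to0$ as $t\to\infty$.

The constants are not optimized, and I do not claim the explicit value of $K_*$ used in [3]. Bounded domains and $d=2$ are not treated.

### Method

Without symmetry, $u$ can concentrate on sets of codimension two with density $8\pi$. On such sets the entropy and the interaction energy are both large, and one must prove that they cancel up to a power-saving error.

We write the interaction energy as an integral over points and scales. Scales with little Dirichlet energy are handled by a stopping argument (§3). At most other scales $u$ is nearly flat, and its density is at most $8\pi$ up to a small error (§§4–5).

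Monotonicity formulas like the one in §2 are known for the Liouville equation [4, 5]. The flatness argument adapts Allard's constancy and harmonic approximation ideas [1]; see also [7]. The use of the mass excess over $8\pi$ goes back to Mizoguchi and Winkler in the radial planar problem; see [9].

## 2. Preliminaries

In §§2–5, $(u,v)$ is a pair as in Theorem 2 with $\mathcal D<\infty$. Constants $C,c$ depend only on $d$ unless a subscript indicates otherwise. We write $g(A)=\int_Ag$. Let $G$ be the Newton kernel and $\kappa=|\mathbb S^{d-1}|$. Set
$$\sigma=|\nabla v|^2,\quad f=\Delta v+u,\quad \omega=\sigma+f^2+|j|,$$
$$Z=2+\int\omega,\quad H=\int u\log(1+u),\quad P=\int u\,(G*u).$$
The stress tensor $S=(\frac\sigma2-u)\mathrm{Id}-\nabla v\otimes\nabla v$ satisfies
$$\operatorname{div}S=-j-f\nabla v,\qquad|\operatorname{div}S|\le\omega .$$
"Testing with $X$" means using $\int S:\nabla X=-\int X\cdot\operatorname{div}S$.

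With $w$ denoting the displacement from $x$, define
$$a(x,r)=\frac{u(B_r(x))}{\kappa r^{d-2}},\qquad \Theta(x,r)=\frac{\sigma(B_r(x))}{r^{d-2}},\qquad q(x,r)=r^{-d}\int_{B_r(x)}(w\cdot\nabla v)^2,$$
$$\mathcal E(x,r)=r^{3-d}\int_{B_r(x)}\big(|\operatorname{div}S|+rf^2\big),\qquad W(x,r)=\int_0^ra(x,s)\frac{ds}s=\int(G(w)-G(r))_+u .$$
These quantities are invariant under the scaling $(u,v)\mapsto(R^2u(R\,\cdot),v(R\,\cdot))$. For uniform density $m$ on a $(d-2)$-plane through $x$, we have $a=m/2\pi$. Thus the critical value of $a$ is $4$.

**Lemma 5.** For $0<r\le R$ and any centre,
$$\Theta(r)+\int_r^R(q+a^2)\frac{ds}s\le C\Big[\Theta(R)+\int_r^R(a+\mathcal E)\frac{ds}s\Big].$$

*Proof.* Let $p(s)=s^{3-d}\int_{\partial B_s}(\partial_\nu v)^2$. The divergence theorem for $Sw$ gives
$$s\,\partial_s\big(\tfrac12\Theta-\kappa a\big)=p-2\kappa a+O(\mathcal E).\tag{2.1}$$
Integrating $u=f-\Delta v$ over $B_s$ gives
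$$\sqrt\kappa\,a\le\sqrt p+C\sqrt{\mathcal E}.\tag{2.2}$$
Since $s\partial_sa\ge-(d-2)a$, integration of (2.1) bounds $\Theta(r)+\int_r^Rp\,ds/s$ by the stated right-hand side. Now use (2.2), $s\partial_sq=p-dq$ and $q\le\Theta$. ∎

We also have the self-energy bound
$$\iint_{B_r\times B_r}G(x-x')u(x)u(x')\le C\int_{B_{2r}}(\sigma+r^2f^2).\tag{2.3}$$
Indeed, the left side equals $\|\nabla\psi\|_2^2$ for $\psi=G*(u1_{B_r})$. If $\zeta$ is a cutoff between $B_r$ and $B_{2r}$, it is at most
$$\int u\zeta\psi=\int\nabla v\cdot\nabla(\zeta\psi)+\int f\zeta\psi .$$
Now use $\|\psi\|_{L^2(B_{2r})}\le Cr\|\nabla\psi\|_2$. Summing (2.3) over a lattice of balls gives $\int uW(x,1)\le CZ$, so $P\le CZ+CM^2$.

### Decomposition by scales

Let $u^*$ be the centred maximal function and $\lambda=(1+u^*)^{-1/2}$. Then $a(x,s)\le s^2/\lambda(x)^2$. Define
$$d\Pi=u(x)\,dx\,\frac{ds}s\quad\text{on }\{\lambda(x)<s<1\},\qquad\Sigma=\Pi\{a\le1\}.$$
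The total mass of $\Pi$ satisfies
$$|\Pi|=\tfrac12\int u\log(1+u^*)\le\tfrac12H+C_M\log(2+H),\tag{2.4}$$
with $C_M$ uniform for $M\le1$. To see this, Jensen's inequality gives
$$\int u\log\frac{1+u^*}{1+u}\le M\log\Big(3+\frac1M\int(u^*-2)_+\Big),$$
and Wiener's $L\log L$ inequality [11] gives $\int(u^*-2)_+\le CH$.

Since $W(x,\lambda(x))\le1$, we obtain, for $M\le1$,
$$P\le2H+C\log(2+H)+\int(a-4)_+\,d\Pi-3\Sigma .\tag{2.5}$$
The last term will absorb an error that has no power saving.

## 3. Scales with little Dirichlet energy

Fix $\Lambda\ge10^d$, put $L=\Lambda Z$, and let
$$b(x)=\sup\{r>0:\ \omega(B_r(x))>Lr^{d-5/2}\},\qquad\sup\emptyset=0 .$$
Then $b\le\Lambda^{-1/d}\le1/10$, and
$$\mathcal E(x,r)\le2L\sqrt r\qquad\text{for }b(x)\le r\le1.\tag{3.1}$$

**Lemma 6.** Let $N\ge1$ and $J\in\mathbb N$. Let $\ell:\mathbb R^d\to[0,1/10]$ be measurable, and suppose that
$$\Theta(x,10\ell(x))+L\sqrt{\ell(x)}\le N\qquad\text{whenever }\ell(x)>b(x).$$
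Let $O=\bigcup_xB_{\ell(x)}(x)$. Then
$$\int u(x)W(x,\ell(x))\,dx\le C\Big(2^JN\,u(O)+\frac\Sigma J+Z\Lambda^{-1/(4d)}\Big).$$

*Proof.* We first treat scales below $b$. By Vitali's lemma, there are disjoint balls $B_{b_i}(x_i)$, with $b_i=b(x_i)>0$, such that each $B_{b(x)}(x)$ lies in a fivefold enlargement of one of them. Disjointness gives $L\sum b_i^{d-5/2}\le Z$.

In Lemma 5 we can absorb $Ca\le a^2/2+C$. With (3.1), this gives $\Theta(x_i,10b_i)\le C(L+\log(1/b_i))$. By (2.3),
$$\int uW(x,b(x))\le C\sum b_i^{d-2}\big(L+\log(1/b_i)\big)\le CZ\sup_ib_i^{1/4}\le CZ\Lambda^{-1/(4d)}.$$

For $1\le k\le J$, let $r_k(x)$ be the largest $r\le\ell(x)$ with $a(x,r)\ge2^{-k-d}$, or $0$ if there is none. Put
$$P_k(x)=\int_0^1a\,1_{\{a\le2^{-k}\}}\frac{ds}s .$$
Then $W(x,\ell)\le P_k(x)+W(x,r_k)$. Points with $r_k\le b$ are covered by the first part.

Apply Vitali's lemma to the remaining balls $B_{r_k(x)}(x)$. This gives disjoint balls $B_i=B_{s_i}(x_i)\subset O$ with $s_i^{d-2}\le C2^ku(B_i)$. Write $\ell_i=\ell(x_i)$. Then
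$$\Theta(x_i,10s_i)+\mathcal E(x_i,10s_i)\le CN+C\int_{s_i}^{\ell_i}a(x_i,s)\frac{ds}s .$$
This follows from the hypothesis and (3.1), together with Lemma 5 if $10s_i<\ell_i$.

For $x\in B_i$ and $s_i<s\le\ell_i/3$, inclusion of balls gives
$$a(x_i,s)\le2^{d-2}a(x,2s),\qquad a(x,2s)\le2^da(x_i,3s)\le2^{-k}.$$
The last integral is therefore at most $C(1+P_k(x))$ for every $x\in B_i$. Applying (2.3) to the enlarged balls and summing,
$$\int uW(x,\ell)\le C2^k\int_Ou\,(N+P_k)+CZ\Lambda^{-1/(4d)}.$$

Finally, average over $k$, using
$$\sum_{k\le J}2^ka\,1_{\{a\le2^{-k}\}}\le2\min(1,2^Ja)\,1_{\{a\le1\}}.$$
In $\sum_k2^k\int_OuP_k$, scales above $\lambda$ contribute at most $2\Sigma$. Scales below $\lambda$ contribute at most $C2^Ju(O)$. ∎

## 4. The density of a flat piece

Fix $0<\delta\le1/(100d^2(d+1))$ and set
$$K=Z^\delta,\qquad\tau=K^{-5},\qquad\rho=\tau^d,\qquad h=\rho^{d+1},\qquad N=Z^{1/2}\ge h^{-10d}.$$
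In this section $Z$ is only a parameter, large in terms of $d$ and $\delta$; the lemma will be applied to rescaled pairs. The constants $C,c$ do not depend on $\delta$.

**Lemma 7.** Assume the following.

- **(A1)** $u(B_{100})\le K$ and $\int_{B_{100}}(|\operatorname{div}S|+f^2)\le1/Z$.
- **(A2)** $\Theta(0,1)\ge N$, $\Theta(0,h)\ge N$ and $a(0,\tau)\ge4$.
- **(A3)** There is $\gamma>0$ with $\gamma\sigma(B_{100})\le K$ such that $|\int\psi(u-\gamma\sigma)|\le CKh\operatorname{Lip}\psi$ for all Lipschitz $\psi$ supported in $B_{100}$.
- **(A4)** $\int_{B_2}u(x)\,(q(x,50)+q(x,4\rho))\,dx\le K^2$.

Then there is $U\subset B_{3\tau}$ such that $\Theta(x,\rho/20)\le N$ whenever $\operatorname{dist}(x,U)\le h$, and
$$a(0,\tau)-4\le\frac CK+\frac C{u(B_{3\tau})}\int_Uu(x)\,W(x,\rho/200)\,dx .$$

*Proof.* **Step 1: an approximating plane.** Lemma 5 and (A1) give
$$\Theta(x,s)\le C\Theta(x,1)+CKh^{-d}\qquad(x\in B_3,\ h\le s\le1),$$
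and $Kh^{-d}\le N\le\sigma(B_1)$. Using cutoffs in (A3), the condition $a(0,\tau)\ge4$ gives $\gamma\sigma(B_1)\ge c$. We then obtain
$$u(B_2)\ge c,\qquad u(B_s(x))\le CKs^{d-2}\quad(x\in B_2,\ \tau\le s\le\tfrac12).$$
So the $c/K$-neighbourhood of any $(d-3)$-plane carries at most half of $u(B_2)$.

Let $\bar x$ be the barycentre of $u1_{B_2}$, and let $A=\int_{B_2}(x-\bar x)\otimes(x-\bar x)\,u$. By the preceding observation, the $d-2$ largest eigenvalues of $A$ are at least $cK^{-2}$. Let $\Gamma$ be the plane through $\bar x$ spanned by their eigenvectors. Use coordinates $(y,z)\in\mathbb R^2\times\mathbb R^{d-2}$ with $\Gamma=\{y=0\}$. For any $x'$ and $\xi$,
$$\int_{B_2}u(x)((x'-x)\cdot\xi)^2dx=u(B_2)((x'-\bar x)\cdot\xi)^2+A\xi\cdot\xi .$$
Taking $\xi=\nabla v(x')$ and using (A4),
$$\int_{B_{40}}\big(|\nabla_zv|^2+((x-\bar x)\cdot\nabla v)^2\big)\le CK^4.$$

On a ball $B$ of radius $s$ centred at $(y_0,z_0)$, test with $X=(y-y_0)\chi$, where $\chi=(1-|w|^2/s^2)_+$. In $B$,
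$$S:\nabla X=\chi(|\nabla_zv|^2-2u)-s^{-2}\Big[(\sigma-2u)|y-y_0|^2-2((y-y_0)\cdot\nabla v)(w\cdot\nabla v)\Big].$$
Therefore
$$\int_B|y-y_0|^2\sigma\le C\int_B\Big[(w\cdot\nabla v)^2+s^2(|\nabla_zv|^2+u)+s^3|\operatorname{div}S|\Big].\tag{4.1}$$
The choice $B=B_{38}(\bar x)$ yields
$$\int_{B_{36}}\big(|\nabla_zv|^2+|y|^2\sigma\big)\le CK^4.\tag{4.2}$$
Since $\Theta(0,h)\ge N\gg K^4h^{-d}$, the origin lies within $2h$ of $\Gamma$. We move the origin to its projection on $\Gamma$, and write $a_0$ for the original value of $a(0,\tau)$.

**Step 2: constancy along the plane.** Let $\zeta(y)$ be a cutoff equal to $1$ for $|y|\le1$ and to $0$ for $|y|\ge2$. Let $\Xi(z)$ be a tangential field and $g(z)$ a function, both supported in $|z|<20$. Test with $\zeta\Xi$ and with $\zeta\,(y_i\nabla_zg-g\,e_i)$, for $i=1,2$. The symmetric gradient of $y_i\nabla_zg-g\,e_i$ is $y_i\nabla_z^2g$. Hence (A1) and (4.2) give
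$$\Big|\int\sigma\zeta\operatorname{div}\Xi\Big|\le CK^4\|\Xi\|_{C^1},\qquad\Big|\int y\,\sigma\zeta\,\Delta g\Big|\le CK^4\|g\|_{C^2}.\tag{4.3}$$

Let $\varphi(z)$ be a radial mollifier supported in the unit ball, and put $E=\int\sigma\zeta\varphi$. For $\psi(z)$ supported in $|z|\le19$, Bogovskii's formula solves $\operatorname{div}\Xi=\psi-(\int\psi)\varphi$ with $\|\Xi\|_{C^1}\le C\|\psi\|_{C^1}$. Thus
$$\Big|\int\sigma\zeta\psi-E\int\psi\,dz\Big|\le CK^4\|\psi\|_{C^1}.\tag{4.4}$$
With (4.2) and (A2), this shows $N\le\sigma(B_{15})\le CE$. Consequently $\int_{B_{15}}|y|\sigma\le CK^2\sqrt E$.

Put $m=\gamma E\le CK$. For $\psi$ supported in $B_{10}$, we have $|\psi(y,z)-\zeta(y)\psi(0,z)|\le C|y|\operatorname{Lip}\psi$. So (A3) and (4.4) give
$$\Big|\int\psi u-m\int_\Gamma\psi\Big|\le CKh\operatorname{Lip}\psi .\tag{4.5}$$
Approximating indicators of balls with transition width $\tau^2$, we find
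$$a_0=\frac m{2\pi}+O(K\tau),\qquad m\ge1,\qquad u(B_{4\tau})\le Cm\tau^{d-2}.\tag{4.6}$$

**Step 3: improvement of the height.** For $|z_0|\le1$, define
$$\bar y(z_0)=E^{-1}\int y\,\sigma\zeta\,\varphi(z-z_0).$$
Then $\|\bar y\|_{C^2}\le CK^2E^{-1/2}$. Let $l$ be its first-order Taylor polynomial at $0$.

Put $\varphi_\rho=\rho^{2-d}\varphi(\cdot/\rho)$. The function $\varphi-\varphi_\rho$ is radial with integral zero. It therefore equals $\Delta g$ for some $g$ supported in the unit ball, with $\|g\|_{C^2}\le C\rho^{-d}$. By (4.3) and (4.4),
$$\int\sigma\zeta\varphi_\rho(z-z_0)=E+O(K^4\rho^{-d}),\qquad\int y\,\sigma\zeta\varphi_\rho(z-z_0)=E\bar y(z_0)+O(K^4\rho^{-d}).\tag{4.7}$$

Choose a maximal $\rho$-separated set $\{z_i\}$ in $\{|z|\le3\tau\}$. Put $Y_i=\{|y|\le\rho,\ |z-z_i|\le\rho\}$. By (4.4) and (4.5),
$$\sigma(Y_i)\le CE\rho^{d-2},\qquad u(B_\rho(0,z_i))\ge c\rho^{d-2}.$$
By (A4), we can choose $x_i\in B_\rho(0,z_i)$ with $\rho^{d-2}\sum_iq(x_i,4\rho)\le CK^2$. Let $y_i$ be the normal component of $x_i$, and put $V_i=\int_{Y_i}|y-y_i|^2\sigma$. The balls $B_{4\rho}(x_i)\supset Y_i$ have bounded overlap, so (4.1) and (4.2) give
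$$\sum_iV_i\le CK^4\rho^2 .$$

Now use (4.7) at $z_0=z_i$, estimating the region $|y|>\rho$ by (4.2):
$$E|\bar y(z_i)-y_i|\le C\rho^{2-d}\sqrt{V_i\,\sigma(Y_i)}+CK^4\rho^{-d}.$$
Hence $\sigma(Y_i)|\bar y(z_i)-y_i|^2\le CV_i+CK^8\rho^{-d-2}/N$. On $Y_i$ we also have $|l(z)-\bar y(z_i)|\le CK^2E^{-1/2}\tau^2$. There are at most $C(\tau/\rho)^{d-2}$ indices, and summing over them gives
$$\int_{\{|y|\le\rho,\ |z|\le3\tau\}}|y-l(z)|^2\sigma\le CK^4\tau^{d+2}.$$

Replace $\Gamma$ by the graph of $l$, and adapt the coordinates by a rigid motion. Points of $B_{100}$ move by at most $CK^2E^{-1/2}\le h$. So (4.5) remains valid for $\psi$ supported in $B_9$, and in the new coordinates
$$\int_{B_9}|y|^2\sigma\le CK^4,\qquad\int_{B_\tau\cap\{|y|\le\rho/2\}}|y|^2\sigma\le CK^4\tau^{d+2}.\tag{4.8}$$

Set $U=B_{2\tau}\cap\{|y|\ge\rho/4\}$. Within distance $h$ of $U$, (4.8) gives $\Theta(x,\rho/20)\le CK^4\rho^{-d}\le N$, as required. Write $\mathcal I=\int_UuW(x,\rho/200)$.

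**Step 4: comparison with the field of the plane.** Let
$$\xi_0=-\frac m{2\pi}\frac y{|y|^2},\qquad\xi=\nabla v-\xi_0,\qquad\nu=u-m\mathcal H^{d-2}|_\Gamma .$$
We claim that
$$\int_{B_\tau}|\xi|\le CK^2\tau^d,\qquad\tau^{-2}\int_{B_\tau}|y|^2|\xi|^2\le CK^4\tau^d+C\mathcal I.\tag{4.9}$$

If $\eta$ is a cutoff between $B_4$ and $B_5$, then
$$\xi=\nabla G*(\eta\nu)-\nabla G*(\eta f)+\mathbf h,$$
with $\mathbf h$ harmonic in $B_4$. The $f$-term has $L^2(B_4)$ norm at most $CZ^{-1/2}$. By (4.8), $\int_{B_4}|y||\mathbf h|\le CK^2$.

This implies $|\mathbf h|\le CK^2$ on $B_1$. Indeed, let $x$ maximize $(3-|x|)^{d+1}|\mathbf h(x)|$ on $B_3$, and put $s=(3-|x|)/2$. Then $|\mathbf h|\le2^{d+1}|\mathbf h(x)|$ on $B_s(x)$. For small $c$, the set $\{|y|<cs\}$ contributes at most $|\mathbf h(x)|/2$ to the mean value formula on this ball. Hence $s^{d+1}|\mathbf h(x)|\le C\int_{B_4}|y||\mathbf h|$.

Split $\nabla G=k_0+k_1$, where
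$$|k_0|\le C|w|^{1-d}1_{\{|w|\le\rho/800\}},\qquad\|k_1\|_{C^1}\le C\rho^{-d}.$$
By (4.5), $|k_1*(\eta\nu)|\le CK$. Thus
$$\int_{B_\tau}|\xi-k_0*\nu|^2\le CK^4\tau^d,\qquad\int_{B_\tau}|k_0*\nu|\le CK\rho .$$
This proves the first part of (4.9).

On $B_\tau\cap\{|y|\ge\rho/2\}$, we have $k_0*\nu=k_0*(u1_U)$. Since $|k_0|*|k_0|\le C|w|^{2-d}1_{\{|w|\le\rho/400\}}$, it follows that $\|k_0*(u1_U)\|_2^2\le C\mathcal I$. On $|y|\le\rho/2$, use (4.8) and $|y||\xi_0|\le CK$. This proves the second part.

**Step 5: the Pohozaev identity.** Let $\chi=\chi_0(|x|/\tau)^2$, where $\chi_0$ is smooth, equals $1$ near $0$, and is supported in $[0,1)$. Let $\mathcal B$ be the symmetric bilinear form with
$$\mathcal B(X,X)=\tfrac12|X|^2\,y\cdot\nabla\chi-(y\cdot X)(\nabla\chi\cdot X).$$
Testing with $y\chi$ and using (4.5),
$$\int\chi|\nabla_zv|^2+\int\mathcal B(\nabla v,\nabla v)=\int u(2\chi+y\cdot\nabla\chi)+O(1/Z)=2m\int_\Gamma\chi+O(Kh/\tau).$$

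Expand $\nabla v=\xi_0+\xi$. Polar coordinates in $y$ give
$$\int\mathcal B(\xi_0,\xi_0)=\frac{m^2}{4\pi}\int_\Gamma\chi .$$
The cross term satisfies $|\mathcal B(\xi_0,\xi)|\le CK|\xi|/\tau$. Moreover, $|\nabla_y\chi|\le C|y|/\tau^2$, $|\nabla_z\chi|\le C\sqrt\chi/\tau$, and the tangential part of $\xi$ is $\nabla_zv$. Hence
$$|\mathcal B(\xi,\xi)|\le\chi|\nabla_zv|^2+C\tau^{-2}|y|^2|\xi|^2 .$$
By (4.9),
$$\frac m{4\pi}(m-8\pi)\int_\Gamma\chi\le CK^4\tau^{d-1}+C\mathcal I .$$
Since $\int_\Gamma\chi=c\tau^{d-2}$ and $K^4\tau=1/K$, the lemma follows from (4.6). ∎

## 5. Proof of Theorem 2

**Proposition 8.** There is $\theta=\theta(d)\in(0,1)$ such that $P\le2H+CZ^\theta$ whenever $M\le1$.

*Proof.* Since $P\le CZ$, we may assume that $Z$ is large and $H\le CZ$. Then $|\Pi|\le CZ$. Use the parameters of §4 and take $\Lambda=K^{1/4}$. Define
$$\ell(x)=\max\Big(b(x),\ \sup\{s\le Z^{-4}:\Theta(x,10s)\le N\}\Big).$$
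Lemma 6, with $N+1$ in place of $N$ and $2^J\simeq Z^{1/4}$, gives
$$\mathcal L:=\int uW(x,\ell(x))\le CZK^{-1/(16d)}+\frac{C\Sigma}{\log Z}.\tag{5.1}$$
Pairs $(x,s)$ with $s\le\ell(x)$ contribute at most $\mathcal L$ to $\int(a-4)_+d\Pi$. We now consider pairs with $s>\ell(x)$, and write $s=\tau r$.

**A square-function bound.** For a large dimensional constant $C_1$, let
$$b_1(x)=\inf\Big\{s>0:\int_s^1\mathcal E(x,s')\frac{ds'}{s'}\le C_1L\Big\}\le b(x).$$
By Lemma 5,
$$\int u(x)\int_{b_1(x)}^1(q+a^2)\frac{ds}s\,dx\le C\int u\,(L+W(x,1))\le CL.\tag{5.2}$$

If $b(x)\le r\le Z^{-8}$ and $x'\in B_{2r}(x)$, then $b_1(x')\le hr$. Indeed, inclusion of balls gives $\mathcal E(x',s')\le CL\sqrt{s'}$ for $r\le s'\le1$. It also gives $\mathcal E(x',s')\le Ch^{-d}L\sqrt r\le1$ for $hr\le s'\le r$.

We will also use, for $g\ge0$,
$$\int\frac{u(x)}{u(B_r(x))}\Big(\int_{B_r(x)}ug\Big)dx\le C\int ug.\tag{5.3}$$
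This follows from Fubini's theorem by covering a ball of radius $r$ with $C$ sets of diameter less than $r$.

**Good cubes.** By the standard one-third trick, there are $3^d$ dyadic grids with the following property. For each $(x,r)$, we can select a cube $Q$ from one of them with $B_{100r}(x)\subset Q\subset B_{C_2r}(x)$.

Let $n=\lceil\log_2(1/h)\rceil$. With $Q'$ ranging over the $n$th generation of subcubes of $Q$, put
$$\Delta(Q)=\sqrt{u(Q)\sigma(Q)}-\sum_{Q'}\sqrt{u(Q')\sigma(Q')}\ge0 .$$
In each grid, telescoping gives $\sum_Q\Delta(Q)\le n\sqrt Z$. Call $Q$ *bad* if $\Delta(Q)>Z^{-1/4}u(Q)$, and *good* otherwise. Then
$$\sum_{Q\text{ bad}}u(Q)\le CZ^{3/4}\log Z .$$

If $Q$ is good and $\gamma=u(Q)/\sigma(Q)\le1$, then
$$\sum_{Q'}\Big(\sqrt{u(Q')}-\sqrt{\gamma\sigma(Q')}\Big)^2=2\sqrt\gamma\,\Delta(Q)\le2Z^{-1/4}u(Q).$$
By Cauchy–Schwarz,
$$\sum_{Q'}|u(Q')-\gamma\sigma(Q')|\le3Z^{-1/8}u(Q)\le3h\,u(Q).\tag{5.4}$$

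**Exceptional pairs.** Discard the pairs satisfying any of the following conditions.

1. $r>Z^{-8}$ or $hr/10\le\ell(x)$. These have $\Pi$-measure at most $C\log Z$.
2. $u(B_{C_2r}(x))>Kr^{d-2}$. By (5.2), the additional measure is at most $CL/K^2$.
3. The selected cube is bad. The measure is at most $CZ^{3/4}\log Z$.
4. The $u$-average of $q(\cdot,50r)+q(\cdot,4\rho r)$ on $B_{2r}(x)$ exceeds $K$. By (5.2), (5.3) and the bound on $b_1$, the additional measure is at most $CL/K$.

By Cauchy–Schwarz and (5.2), the discarded pairs contribute at most $CL/\sqrt K=CZK^{-1/4}$ to $\int a\,d\Pi$.

**The remaining pairs.** Take a remaining pair with $a(x,\tau r)\ge4$, and rescale $B_r(x)$ to $B_1$. The hypotheses of Lemma 7 hold:

- (A1) follows from (3.1) and the exclusion of conditions 1 and 2.
- (A2) follows from $\ell(x)<hr/10$.
- These two imply $\gamma\le1$, so (A3) follows from (5.4).
- (A4) follows from the exclusion of conditions 2 and 4.

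In the original variables, Lemma 7 says that $\ell\ge\rho r/200$ on the $hr$-neighbourhood of $U$. Put $A_r=\{\ell<hr/10\}$. Since $x\in A_r$,
$$U\subset U_r:=\{x':hr\le\operatorname{dist}(x',A_r)\le r\}.$$
Therefore
$$a(x,\tau r)-4\le\frac CK+\frac C{u(B_{3\tau r}(x))}\int_{B_{3\tau r}(x)\cap U_r}u(x')W(x',\ell(x'))\,dx'.$$

The sets $A_r$ increase with $r$. So if $x'\in U_r\cap U_{r'}$ and $r'<r$, then $r'\ge hr$. Hence $\int1_{U_r}(x')\,dr/r\le\log(1/h)$. Integrating with the help of (5.3), and then using (5.1),
$$\int(a-4)_+d\Pi\le CZK^{-1/4}+C\log(1/h)\,\mathcal L\le CZK^{-1/(16d)}\log Z+C\delta\,\Sigma .$$
Here $C$ is independent of $\delta$. Choose $\delta$ so that $C\delta\le3$, and apply (2.5). ∎

It remains to remove the Dirichlet energy from $Z$.

**Lemma 9.** For each $\eta>0$, the bound $P\le\eta(Z+H)+C_{\eta,M}$ holds in each of the following cases:

- (a) $M$ is sufficiently small in terms of $d$ and $\eta$;
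- (b) $d=3$ and $I$ is sufficiently small in terms of $\eta$.

*Proof.* By (2.4), $\Sigma\le H+C_M$. Also $P\le\int uW(x,s)+CM^2s^{2-d}$ for every $s>0$.

For (a), apply Lemma 6 with $\ell\equiv1/10$ and $N=2L$. Choose $J$ and $\Lambda$ large, and then $M$ small.

For (b), note that $\mathcal E\le2Z$ at radii up to $1$. For $s\le1/10$, (2.3) and Lemma 5 give
$$\int_{|x|<2s}uW(x,s)\le Cs\log(1/s)\,Z+C_{s,M}.$$
Fix $s$ small. Apply Lemma 6 with $\ell=s1_{\{|x|\ge2s\}}$ and $N=2L/s$, so that $u(O)\le I/s^2$. Choose $J$ and $\Lambda$ large, and then $I$ small. ∎

*Proof of Theorem 2.* Put $g=\Delta v-\alpha v+u$, so that $(\alpha+|\xi|^2)\hat v=\hat u-\hat g$. Splitting frequencies at $|\xi|=\alpha$ gives $\alpha\|v\|_2\le\|\nabla v\|_2+\|g\|_2+C_{\alpha,M}$. Thus
$$Z\le C(\|\nabla v\|_2^2+\mathcal D)+C_{\alpha,M}.\tag{5.5}$$
Since $\int uv\le\sqrt P\,\|\nabla v\|_2$,
$$\tilde F\ge H-\tfrac12P,\qquad H+\tfrac14\|\nabla v\|_2^2\le P+\tilde F.$$
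Apply Lemma 9 with a small dimensional $\eta$. In either of its two cases, we obtain
$$Z\le C(\tilde F_++\mathcal D)+C_{\alpha,M}.\tag{5.6}$$
If $M$ is small and $\tilde F\le0$, Proposition 8 now gives $-\tilde F\le CZ^\theta\le C_{\alpha,M}(1+\mathcal D)^\theta$.

The general case follows by scaling. This replaces $M$ by $R^{2-d}M$, $\alpha$ by $R^2\alpha$, and $\tilde F$ by $R^{2-d}(\tilde F+O(M|\log R|))$. It changes $\mathcal D$ by a factor bounded in terms of $R$. ∎

## 6. Blow-up

Constants may now depend on $\varepsilon,\alpha,M$. Along solutions, $\mathcal D\le\varepsilon D+\sqrt{MD}$. Let $g=(\pi(1+I))^{-d/2}e^{-|x|^2/(1+I)}$. Since $g\le1$, we have $\log(1+1/u)\le g/u-\log g$. Hence
$$\tilde F\le F+\tfrac{dM}2\log(1+I)+C=\Phi+\tfrac{dM}2\log(1+1/I)+C.\tag{6.1}$$

**Lemma 10.** There is $I_*=I_*(d,\varepsilon,\alpha,M)>0$ such that, at any positive time, $I\le I_*$ and $\Phi\le0$ imply $DI\ge4d^2M^2$.

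*Proof.* Otherwise there is a sequence of pairs with $I\to0$, $\Phi\le C$ and $DI<4d^2M^2$. The ratio $DI/M^2$ is scale invariant. By one fixed rescaling, we may therefore prescribe $M$.

Put $s^2=2I/M$. Then $u(B_s)\ge M/2$, so
$$\int_s^{2s}a(0,r)^2\frac{dr}r\ge cM^2s^{4-2d},$$
with $c$ dimensional. Moreover, $D\le8d^2Ms^{-2}$, $\|j\|_1=O(1/s)$ and $\tilde F_+=O(\log(1/s))$.

If $d\ge4$, take $M$ small. Then (5.6) gives $Z=O(s^{-2})$. Since $\mathcal E(0,r)\le2Zr^{3-d}$, Lemma 5 gives $s^{4-2d}=O(s^{1-d})$. This is false.

If $d=3$, then (5.6) gives $Z\le C_0\varepsilon Ms^{-2}+O(1/s)$. Here and below $C_0$ denotes an absolute constant. Let $\Theta^*=\sup_{s\le r\le1}\Theta(0,r)$. For $s\le r\le1$,
$$\mathcal E(0,r)\le\|j\|_1+\sqrt{rZ\Theta^*}+rZ .$$
Lemma 5 therefore gives
$$\Theta^*+M^2s^{-2}\le C_0\big(Z+\sqrt{Z\Theta^*}\big)+O(s^{-1}\log(1/s)).$$
Thus $M^2\le C_0\varepsilon M+o(1)$. This is false if $M$ was prescribed large enough. ∎

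*Proof of Theorem 1.* By Theorem 2 and (6.1),
$$-\Phi\le C(1+D)^\theta+\tfrac{dM}2\log(1+1/I).$$
Suppose $\Phi\le-C_*$ at some positive time. If $I\ge I_*$, the logarithm is bounded. If $I\le I_*$, it is at most $C\log(2+D)$ by Lemma 10. For $C_*$ large, in both cases
$$-\Phi\le CD^\theta\qquad\text{and}\qquad DI\ge4d^2M^2 .$$
By (1.1),
$$\Phi'\le-D\Big(1-\frac{dM}{\sqrt{DI}}\Big)\le-\frac D2\le-c|\Phi|^{1/\theta}.$$
So the condition $\Phi\le-C_*$ persists. After enlarging $C_*$, integration gives the bound on $T$ with $\beta=1/\theta-1$.

For $\alpha=0$, the quantity $\log I+\frac2{dM}F-(1+\frac2d)\log M$ is invariant under the scaling of (KS). Scaling to $M=1$ gives the criterion (1.2). ∎

*Proof of Corollary 3.* Suppose $T>1$. Theorem 1, applied from time $1/2$, gives $\Phi(1/2)\ge-C$. Since $F(0)\le C\log(1/s)$, (1.1) yields
$$\int_0^{1/2}D\le Y:=C\log(1/s).$$

Let $\psi=\psi_0(\cdot/s)$, where $\psi_0$ is a cutoff equal to $1$ on $\operatorname{supp}\phi$. Then
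$$\int u(t)\psi\ge\int\phi-Cs^{-1}\sqrt{tY}\ge\tfrac12\int\phi\qquad\text{for }t\le t_1:=cs^2/Y.$$
At some time $t\le t_1$, we have $\|v_t\|_2\le CY/s$ and $\|v-v_0\|_2\le Cs$. At this time,
$$\tfrac12\int\phi\le\int u\psi=\varepsilon\int v_t\psi+\int v\,(\alpha-\Delta)\psi\le Cs^{d/2-1}Y+Cs^{d-2}\|v_0\|_\infty .$$
This fails for small $s$. The last assertion follows by scaling, with $A=s^{2-d}$. ∎

## 7. Global solutions in three dimensions

We prove Theorem 4. Assume $T=\infty$, and scale so that $M$ is small. The maximum principle gives $v\ge0$. Constants may now depend on the solution.

**Step 1: good times.** By Theorem 1, $\Phi(t)>-C_*$ for all $t$. With (1.1), this gives $\int_0^tD\le C\log(2+t)$. So there are times $t_n\to\infty$ with $D(t_n)\le Ct_n^{-1}\log t_n$. We work at these times.

Put $k=|j|/\sqrt u$ and $\phi=(ue^{-v})^{1/2}$. Then
$$|\nabla\phi|=\tfrac12e^{-v/2}k,\qquad\|k\|_2^2\le D,\qquad\|\phi\|_6^2\le CD.$$
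Where $u\ge e^{3v}$, we have $u\log(1+u)\le u^2\le\phi^6$. Elsewhere, $\log(1+u)\le1+3v$. Hence $H\le C+3\int uv$.

Duhamel's formula gives $\|v(t)\|_2\le C(1+t)^{1/4}$. Consequently,
$$\|\nabla v\|_2^2\le\int uv+\varepsilon\|v\|_2\|v_t\|_2\le\sqrt P\,\|\nabla v\|_2+o(1).$$
Thus $H+\|\nabla v\|_2^2\le4P+C$. By (5.5) and Lemma 9(a), $Z(t_n)\le C$.

**Step 2: pointwise bounds.** Write $\mathsf l_r=1+\log(1/r)$ for $r\le1$. Since $\mathcal E\le2Z$, Lemma 5 gives $\Theta(x,r)+a(x,r)^2\le C\mathsf l_r$. Cauchy–Schwarz then improves the error bound to $\mathcal E(x,r)\le C\sqrt{r\mathsf l_r}$.

Integrating (2.1), and using (2.2) and $a(x,\lambda)\le1$, we get
$$\int_{\lambda}^1(a^2-2a)\frac{ds}s\le C.$$
Now $a^2-2a\ge-1$ and $a\le2+\frac12(a^2-2a)$. For $\lambda\le r\le1$, it follows that
$$W(x,r)\le C+2\log(r/\lambda)+\tfrac12\log(1/r).$$
Hence, for all $r\le1$,
$$e^{W(x,r)/2}\le C\big(1+r^{3/4}/\lambda(x)\big).\tag{7.1}$$

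Green's formula on unit balls gives $v=W(\cdot,1)+O(1)$, because $f$ and $\nabla v$ are bounded in $L^2$. Let $|x-x'|=r\le1$. The kernel of $W(\cdot,1)-W(\cdot,r)$ changes by at most $Cr(r+|w|)^{-2}$ under a shift of length $r$. Our bound on $a$ therefore gives
$$v(x)-v(x')\le W(x,r)+C\sqrt{\mathsf l_r}\le W(x,r)+\tfrac14\log(1/r)+C.\tag{7.2}$$

**Step 3: smallness of $u$.** Use $\phi(x)\le C\int|\nabla\phi(x')|\,r^{-2}dx'$, where $r=|x-x'|$. By (7.1), (7.2) and $v\ge0$,
$$\sqrt{u(x)}\le C\int_{r\le1}r^{-17/8}k+\frac C{\lambda(x)}\Big(\int_{r\le1}r^{-11/8}k+\int_{r>1}r^{-2}k\Big).$$
The first kernel lies in $L^{4/3}$ and the other two lie in $L^2$. Therefore
$$u\le CD(1+u^*)+\Psi^2,\qquad\|\Psi\|_4^2\le CD.$$
Split $u$ at height $CD$ and use the $L^2$ maximal inequality. This gives $\|u\|_2\le C\sqrt D+CD\|u\|_2$, so $\|u(t_n)\|_2\to0$.

Also $\|\nabla^2v\|_2\le\|u\|_2+\varepsilon\|v_t\|_2\to0$ at these times. By interpolation,
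$$\eta_n:=\|u(t_n)\|_{3/2}+\|\nabla v(t_n)\|_3\to0 .$$

**Step 4: decay.** Restart time at $t_n$, and let $X(t)=\sup_{s\le t}s^{1/4}\|u(s)\|_2$. Duhamel's formula and the heat kernel estimates give
$$\|\nabla v(t)\|_4\le Ct^{-1/8}(\eta_n+X),\qquad X\le C\eta_n+CX(\eta_n+X).$$
For large $n$, continuity shows that $X$ stays bounded. Thus $\|u(t)\|_2\to0$, and $\|\nabla v(t)\|_4$ is bounded for $t\ge1$.

Finally, for $t\ge1$ and $0<s\le1$,
$$\|u(t+s)\|_\infty\le Cs^{-3/4}\|u(t)\|_2+C\int_0^s(s-s')^{-7/8}\|u(t+s')\|_\infty\,ds'.$$
The singular Gronwall lemma gives $\|u(t+1)\|_\infty\le C\|u(t)\|_2\to0$. ∎
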